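\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amsthm,amssymb,enumitem,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{qst}[thm]{Question}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem*{mainthm}{Theorem}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Isom}{\mathrm{Isom}}

\begin{document}

\title{No Uniform Hyperbolization for Free-by-Cyclic Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By Thurston's theorem, the mapping torus of every pseudo-Anosov homeomorphism has a hyperbolic structure. We show that this has no analogue for fully irreducible elements of $\Out(F_r)$ in any rank $r\geq 3$, even if $\HH^3$ is replaced by an arbitrary Gromov hyperbolic space with bounded hyperbolicity constant and bounded entropy. The failure is generic for random walks, and it also occurs for automorphisms with a lone axis in Outer Space. We further show that almost every point in the boundary of the free factor graph is not an ending lamination for any finite entropy action of $F_r$ on any hyperbolic space. The main tool is a double limit theorem for free groups acting on hyperbolic spaces.
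\end{abstract}

\maketitle

\section{Introduction}

Fix $r\geq 3$ and let $F=F_r$ be the free group of rank $r$. An element $\varphi\in\Out(F)$ is \emph{fully irreducible} if it has no periodic conjugacy class of nontrivial proper free factors. Much of the theory of these elements asks how closely they resemble pseudo-Anosov mapping classes. For instance, a pseudo-Anosov has a single axis in Teichm\"uller space, while a fully irreducible has in general a whole bundle of axes in Outer Space \cite{hm11}. Mosher and Pfaff \cite{mp16} determined which ageometric fully irreducibles have a \emph{lone axis}, and so behave in this respect exactly as a pseudo-Anosov does.

This paper concerns a deeper property of a pseudo-Anosov. Its mapping torus is a hyperbolic $3$-manifold \cite{t86,o96}. Thus one space, $\HH^3$, serves for all monodromies at once, and this is what allows the combinatorics of the axis to be compared uniformly with the geometry of the mapping torus, as in \cite{m10}. For free groups, each monodromy taken separately behaves well. If $\varphi$ is \emph{atoroidal}, meaning that it has no periodic nontrivial conjugacy class, then $G_\varphi=F\rtimes_\varphi\ZZ$ is word hyperbolic \cite{bf92,b00}. It is then cubulated \cite{hw15}, and so it has an Anosov representation in some dimension \cite{dfwz}. All the constants in these results depend on $\varphi$.

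\begin{qst}\label{q:main}
Is there a uniform hyperbolization theorem in rank $r$? For example, is there an $N$ such that $G_\varphi$ is a discrete subgroup of $\Isom(\HH^N)$ for every fully irreducible $\varphi\in\Out(F_r)$, or at least for a generic one, or for those with a lone axis?
\end{qst}

We show that the answer is no, even for a very weak notion of hyperbolic structure. Suppose $F$ acts by isometries on a geodesic hyperbolic space $X$. The \emph{entropy} and the \emph{length function} of the action are
\[
h(X)=\limsup_{t\to\infty}\frac1t\log\#\{g\in F: d(x,gx)\leq t\},\qquad \ell_X(g)=\lim_{n\to\infty}\frac{d(x,g^nx)}{n}.
\]
After rescaling, we may take $X$ to be $1$-hyperbolic. Define
\[
\kappa(\varphi)=\inf\{h(X): X\text{ is $1$-hyperbolic and }\ell_X\circ\varphi^k=\ell_X\text{ for some }k\geq1\}.
\]
Any action of $G_{\varphi^k}$ gives such a length function. So $\kappa(\varphi)$ is finite when $\varphi$ is atoroidal, and $\kappa(\varphi)\leq N-1$ when $G_\varphi$ is discrete in $\Isom(\HH^N)$. A fully irreducible that is not atoroidal is induced by a pseudo-Anosov \cite{bh92}, so it has $\kappa(\varphi)\leq2$. In rank two this covers every fully irreducible.

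Call a probability measure $\mu$ on $\Out(F)$ \emph{full} if the semigroup generated by its support contains a normal subgroup of $\Out(F)$ that has a fully irreducible element. The uniform measure on a finite symmetric generating set of $\Out(F)$, or of a finite index subgroup, is full. We write $\varphi_n$ for the position at time $n$ of the $\mu$-random walk.

\begin{mainthm}\textbf{\ref{t:main}} \emph{Let $r\geq3$ and $K>0$.
\begin{enumerate}
\item If $\mu$ is full then, with probability tending to $1$, the element $\varphi_n$ is atoroidal and fully irreducible, and $\kappa(\varphi_n)\geq K$.
\item There is an ageometric fully irreducible $\varphi\in\Out(F_r)$ with a lone axis and $\kappa(\varphi)\geq K$.
\end{enumerate}}
\end{mainthm}

In particular, for any fixed $N$, the mapping torus of a random element of $\Out(F_3)$ is a hyperbolic group that is not discrete in $\Isom(\HH^N)$ and is not the fundamental group of any $N$-manifold with curvature in $[-N,-1]$. See Corollary~\ref{c:geom}.

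The second main result involves no bound on dimension or entropy. Every minimal filling geodesic lamination on a surface is an ending lamination of a Kleinian surface group. For $F$, the role of these laminations is played by the dual laminations $L_\xi$ of the points $\xi$ in the boundary of the free factor graph $\FF$ \cite{br15,h12}. Some of them are ending laminations. For instance, if $\xi$ is fixed by an atoroidal fully irreducible $\varphi$, then the two ends of each leaf of $L_\xi$ are identified in $\partial G_\varphi$ \cite{m97,kl15}. We show that this almost never happens, however the ambient space is chosen. Below, $\|g\|$ is cyclically reduced word length, and a primitive element is regarded as a vertex of $\FF$.

\begin{mainthm}\textbf{\ref{t:ends}} \emph{There is a dense $G_\delta$ set $\mathcal R\subset\partial\FF$, of measure one for the hitting measure of every full $\mu$, with the following property. Let $\xi\in\mathcal R$, and let $F$ act with finite entropy on any geodesic hyperbolic space $X$. Then the leaves of $L_\xi$ map to uniform quasigeodesics in $X$, and no sequence of primitive elements $g_n\to\xi$ satisfies $\ell_X(g_n)/\|g_n\|\to0$.}
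\end{mainthm}

Both theorems rest on a positive result. The compactness theorem at the center of Thurston's proof does hold for free groups, and in all hyperbolic spaces. Fix a basis $S$ of $F$ and set $R(X)=\inf_x\max_{s\in S}d(x,sx)$. Call $\xi\in\partial\FF$ \emph{free} if it is represented by a free action on an $\RR$-tree. The remaining points of $\partial\FF$ all come from surfaces.

\begin{mainthm}\textbf{\ref{t:dl}} \emph{Let $\xi\neq\eta$ be points of $\partial\FF$, with $\xi$ free. Let $X_n$ be $1$-hyperbolic spaces with $F$-actions of uniformly bounded entropy. Suppose there are primitive elements $g_n\to\xi$ and $g_n'\to\eta$ for which $\ell_{X_n}(g_n)/\|g_n\|$ and $\ell_{X_n}(g'_n)/\|g'_n\|$ are bounded. Then $R(X_n)$ is bounded.}
\end{mainthm}

The obstruction to hyperbolization arises as follows. Let $a,b,c\in S$, and let $\theta$ be the transvection $c\mapsto cw$, where $w$ is a long word in $a$ and $b$. Suppose an axis passes through the bases $S$ and $\theta(S)$, and follows the axis of a fixed atoroidal fully irreducible for a while before and after. In a hyperbolic structure on the mapping torus, the double limit theorem bounds the displacement of both bases, independently of $w$. The two bases share $a$ and $b$, so they have small displacement at nearby points. Hence $w=c^{-1}\theta(c)$ has bounded displacement. We construct words $w$ for which bounded entropy makes this impossible. The result is an open set of pairs of boundary points that cannot both be ends of one action (Theorem~\ref{t:forbidden}), and a random axis eventually passes through a translate of this configuration.

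The proof of Theorem~\ref{t:dl} follows the outline of Otal's proof \cite{o96} of Thurston's theorem: degenerate to an $\RR$-tree, as in \cite{b88,p88}, and realize a lamination there. The closest earlier results we know are the double limit theorems for handlebodies in $\HH^3$ \cite{ks02,klo16}, which use laminations on a boundary surface. Using an entropy bound in place of the Margulis lemma is an idea of Besson, Courtois, Gallot and Sambusetti \cite{bcgs}. Ending invariants for general actions of hyperbolic groups are studied by Mitra \cite{m97} and by Minsky and Wang \cite{mw26}. Obstructions to low-dimensional representations of other random groups appear in \cite{bu16,kl19}. They are algebraic, and unrelated to the one found here.

\subsection{Remarks and further questions}

Our method applies to actions on hyperbolic spaces, and among finite index subgroups of $G_\varphi$ it applies to the groups $G_{\varphi^k}$. It leaves the following open.
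\begin{itemize}
\item For fixed $r$, is there a Lie group of higher rank containing every $G_\varphi$ as a discrete subgroup?
\item Does uniform hyperbolization hold after passing to arbitrary finite index subgroups?
\item How fast does $\kappa(\varphi_n)$ grow, and which $\xi\in\partial\FF$ are ending laminations?
\end{itemize}

\section{Preliminary definitions and notation}\label{S:Prelims}

Throughout, $S=\{a,b,c,s_4,\dots,s_r\}$ is a fixed basis of $F$, and $|v|$ is word length in $S$.

\subsection{Hyperbolic spaces}

A geodesic space is \emph{$1$-hyperbolic} if each side of each geodesic triangle lies in the closed $1$-neighborhood of the other two. This includes all CAT$(-1)$ spaces. We write $(y|z)_x$ for the Gromov product. There is a universal constant $\Delta\geq1$ for which the following standard facts hold in every $1$-hyperbolic space. See \cite{cdp}, and see \cite{b88,p88} for the commutator estimate.

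\begin{enumerate}[label=(H\arabic*)]
\item $(y|z)_x\geq\min\{(y|u)_x,(u|z)_x\}-\Delta$. If $t\leq(y|z)_x$, then the points of $[x,y]$ and $[x,z]$ at distance $t$ from $x$ are within $\Delta$ of each other.
\item An isometry moving $x$ and $y$ by at most $D$ moves each point of $[x,y]$ by at most $3D+4$.
\item If $g$ and $g'$ both move $x$ and $y$ by at most $D$, and $d(x,y)\geq\Delta(D+1)$, then the commutator $[g,g']$ moves the midpoint of $[x,y]$ by at most $\Delta$.
\item $\ell(g)\geq d(x,gx)-2(gx|g^{-1}x)_x-\Delta$. If the right side is positive, the attracting and repelling points $g^\pm$ of $g$ satisfy $(g^\pm|g^{\pm1}x)_x\geq\frac12d(x,gx)-\Delta$.
\item For each $C$ there are $M,C'$ with the following property. If $d(y_i,y_{i+1})\leq2$ for all $i$, and $d(y_i,y_j)\geq|i-j|/C-C$ whenever $|i-j|\leq M$, then $d(y_i,y_j)\geq|i-j|/C'-C'$ for all $i,j$.
\end{enumerate}

The reason for (H3) is that, away from the ends of $[x,y]$, each of $g$ and $g'$ agrees with a translation of the segment up to a universal error.

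\begin{df}[The class $\cH_K$]
We let $\cH_K$ denote the class of $1$-hyperbolic spaces $X$ with an isometric $F$-action such that $h(X)\leq K$. For an automorphism $\Phi$ of $F$, we write $X^\Phi$ for the same space with $g$ acting as $\Phi(g)$. Then $h(X^\Phi)=h(X)$ and $\ell_{X^\Phi}=\ell_X\circ\Phi$. We use the same notation for an outer automorphism, after choosing a representative.
\end{df}

\subsection{Laminations}

A \emph{line} is a pair of distinct points of $\partial F$. We also view it as a geodesic in the Cayley tree, labeled by a bi-infinite reduced word. A \emph{lamination} is a closed set $L$ of lines, called its \emph{leaves}, that is invariant under $F$ and under reversal. A \emph{word of $L$} is a finite subword of a leaf. A finitely generated subgroup $H$ \emph{carries} a line if both endpoints lie in $\partial H$. For $M\geq1$, let $N_M(L)\supset L$ be the lamination consisting of all lines whose subwords of length $M$ are words of $L$.

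\begin{df}[Realized laminations]
Suppose $F$ acts by isometries on $X$, and let $x\in X$. A lamination $L$ is \emph{realized} in $X$ if there is a $C$ such that
\[
d(x,vx)\geq |v|/C-C\quad\text{for every word $v$ of $L$.}
\]
\end{df}

This says that the orbit map sends the leaves to uniform quasigeodesics, so it does not depend on $x$ or on $S$. In particular, $L$ is realized in $X^\Phi$ if and only if $\Phi(L)$ is realized in $X$.

\subsection{Trees}

The closure $\overline{CV_r}$ of Outer Space $CV_r$ is the compact space of projective classes of minimal very small $F$-actions on $\RR$-trees \cite{cl95,bf94}. A minimal nontrivial action with trivial arc stabilizers is very small. The \emph{dual lamination} $L(T)$ of a very small tree is the intersection, over $\varepsilon>0$, of the closures of the sets of axes of elements $g\neq1$ with $\ell_T(g)<\varepsilon$. For a basis $S'$ and $p\in T$, let $\mathrm{vol}(S',p)=\sum_{s\in S'}d(p,sp)$. We use the following facts about very small trees.

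\begin{enumerate}[label=(T\arabic*)]
\item If $v$ is a subword of a leaf of $L(T)$ written in the basis $S'$, then $d(p,vp)\leq2\,\mathrm{vol}(S',p)$. This is a consequence of bounded backtracking \cite[Sections 3 and 4]{chl08}.
\item If $T$ has dense orbits and $p\in T$, there are bases $S'$ with $\mathrm{vol}(S',p)$ arbitrarily small \cite{ll03}, \cite[Section 3]{chl08}.
\item If $\ell_{T_n}\to\ell_T$ and $p\in T$, there are $p_n\in T_n$ with $d(p_n,gp_n)\to d(p,gp)$ for all $g\in F$ \cite{p89}.
\item There is a continuous homogeneous pairing $\langle T,m\rangle$ between very small trees and geodesic currents, which equals $\ell_T(g)$ when $m$ is the counting current of $g$ \cite{kl09}. It vanishes if and only if $m$ is supported in $L(T)$ \cite[Theorem 1.1]{kl10}.
\end{enumerate}

\subsection{The free factor graph}

The vertices of $\FF$ are the conjugacy classes of nontrivial proper free factors, and edges record inclusion. This graph is hyperbolic, and its loxodromic isometries in $\Out(F)$ are exactly the fully irreducibles \cite{bf14}. We rescale $\FF$ to be $1$-hyperbolic, and let $\overline\FF$ be the union of its vertex set with $\partial\FF$. We let $\Out(F)$ act on the left, and take the vertex $o$ given by $\langle a\rangle$ as basepoint. The coarse projection $\pi\colon CV_r\to\FF$ sends a marked graph to the factors of its proper subgraphs.

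A very small tree in $\partial CV_r$ is \emph{arational} if no proper free factor carries a leaf of its dual lamination. The following results are due to Bestvina--Reynolds, Hamenst\"adt, Reynolds, and Coulbois--Hilion--Reynolds.

\begin{enumerate}[label=(F\arabic*)]
\item The points of $\partial\FF$ are the classes of arational trees, two trees being equivalent when they have the same dual lamination. If $Y_n\in CV_r$ converge to $T\in\overline{CV_r}$, then $\pi(Y_n)\to\xi\in\partial\FF$ if and only if $T$ is an arational tree in the class $\xi$ \cite{br15,h12}.
\item An arational tree has dense orbits. Either it is free and indecomposable, or it is dual to a minimal filling measured lamination on a surface with one boundary component \cite{r12}.
\item If $T$ is free and arational, then no finitely generated subgroup of infinite index carries a leaf of $L(T)$ \cite{r11}.
\item If $T$ is free and arational, and $T'$ is a very small tree with $L(T')\cap L(T)\neq\emptyset$, then $L(T')=L(T)$. Indeed, $L(T)$ has a unique minimal sublamination \cite{chr15}, which must lie in $L(T')$, and then \cite[Corollary 4.3]{br15} applies.
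\end{enumerate}

For $\xi\in\partial\FF$, let $L_\xi$ be the dual lamination of the trees in the class $\xi$. For a vertex $z$ of $\FF$, let $L_z$ be the set of lines carried by the factors in the class $z$. Then $L_{\varphi z}=\varphi(L_z)$ for all $z\in\overline\FF$. If $\xi$ is not free, the periodic leaves of $L_\xi$ are the lifts of the boundary curve of the surface. It follows that both fixed points of an atoroidal fully irreducible are free.

\section{The Double Limit Theorem}\label{S:DL}

Bounded entropy will be used only through the following observation. Suppose $X\in\cH_K$, and suppose $k$ elements of $F$ freely generate a free semigroup and each move $x$ by at most $t>0$. Then $k^n$ distinct elements move $x$ by at most $nt$, so
\begin{equation}\label{e:count}
\log k\leq Kt.
\end{equation}

\begin{lem}\label{l:acyl}
For each $K$ there is a constant $C_K$ with the following property. If $X\in\cH_K$, and noncommuting elements $u,v\in F$ both move $x$ and $y$ by at most $D$, then $d(x,y)\leq C_K(D+1)$.
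\end{lem}

\begin{proof}
Fix an integer $k>e^{K\Delta}$. The elements $u$ and $[u,v]$ do not commute, so they freely generate a free group. Hence so do the $k$ elements
\[
u^j[u,v]u^{-j}=[u,u^jvu^{-j}],\qquad 1\leq j\leq k.
\]
Each of these is a commutator of two elements that move $x$ and $y$ by at most $(2k+1)D$. If $d(x,y)\geq\Delta((2k+1)D+1)$, then by (H3) they all move the midpoint of $[x,y]$ by at most $\Delta$. This contradicts \eqref{e:count}. So $C_K=\Delta(2k+1)$ works.
\end{proof}

Lemma~\ref{l:acyl} will show that rescaled limits of actions in $\cH_K$ are trees with cyclic arc stabilizers. We cannot assume that these trees are very small, so we treat nontrivial arc stabilizers by a direct argument. Here and below, the trivial group counts as cyclic.

\begin{lem}\label{l:simplicial}
Let $\xi\in\partial\FF$ be free. Then $L_\xi$ is realized in every simplicial $F$-tree $T$ with unbounded orbits and cyclic edge stabilizers.
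\end{lem}

\begin{proof}
We may assume that the action is minimal and has no inversions. Then $T/F$ is finite, and each vertex stabilizer $F_y$ is finitely generated and of infinite index. Subdivide the Cayley tree equivariantly so that it has an equivariant simplicial map $f$ to $T$, where edges are allowed to collapse. The vertices that map to a given vertex $y$ form finitely many $F_y$-orbits. Since $F_y$ is finitely generated, it acts cocompactly on their convex hull $H_y$.

We claim that there is a $Q$ such that each leaf of $L_\xi$ meets each $H_y$ in at most $Q$ edges. Otherwise, since there are finitely many orbits of vertices, leaves meet a single $H_y$ in arbitrarily long segments. Translate the midpoints of these segments into a compact set using $F_y$, and pass to a limit. This gives a leaf contained in $H_y$. That leaf is carried by $F_y$, contrary to (F3).

Now consider a leaf segment from $1$ to $v$. Let $y_0,\dots,y_d$ be the vertices of the geodesic from $f(1)$ to $f(v)$. The times at which the image of the segment is at $y_i$ lie in an interval of length $Q$. Because $T$ is a tree, the first visit to $y_{i+1}$ comes immediately after a visit to $y_i$. Hence $|v|\leq(Q+1)(d+1)$.
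\end{proof}

\begin{lem}\label{l:bind}
Let $\xi\in\partial\FF$ be free, and let $L'$ be a lamination disjoint from $L_\xi$. Let $T$ be a minimal nontrivial $\RR$-tree for $F$ with cyclic arc stabilizers. Then $L_\xi$ or $L'$ is realized in $T$.
\end{lem}

\begin{proof}
Fix $p\in T$.

\smallskip
\emph{Case 1: all arc stabilizers are trivial.} Then $T$ is very small. We first show that a lamination $L$ which is not realized in $T$ must meet $L(T)$. There are words $v_n$ of $L$ with $|v_n|\to\infty$ and $d(p,v_np)/|v_n|\to0$. Append at most one letter to $v_n$ to obtain a cyclically reduced word $g_n$. The counting currents of the $g_n$, divided by $\|g_n\|$, subconverge to a nonzero current $m$ supported in $L$. By (T4) we have $\langle T,m\rangle=0$, so the support of $m$ also lies in $L(T)$.

Thus if $L_\xi$ is not realized, then $L(T)=L_\xi$ by (F4). In that case $L'$ is disjoint from $L(T)$, and so $L'$ is realized.

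\smallskip
\emph{Case 2: some $z\neq1$ fixes a nondegenerate arc $I$ pointwise.} We show that $L_\xi$ is realized, by averaging over simplicial trees. Let $Z$ be the maximal cyclic subgroup containing $z$, and let $e=[Z:\langle z\rangle]$. If $gI\cap g'I$ is nondegenerate, then $gzg^{-1}$ and $g'zg'^{-1}$ commute, and hence $gZ=g'Z$. For a segment $J$ and a point $t\in I$, put
\[
n_t(J)=\#\{g\langle z\rangle\in F/\langle z\rangle: gt\in J\}.
\]
Almost every point of $J$ lies in $gI$ for at most $e$ cosets $g\langle z\rangle$. Therefore
\begin{equation}\label{e:average}
\int_I n_t(J)\,dt=\sum_{g\langle z\rangle}\mathrm{length}(gI\cap J)\leq e\cdot\mathrm{length}(J).
\end{equation}

By minimality, $T$ is the union of the countably many segments $[gp,g'p]$. In particular it has countably many branch points. So almost every $t\in I$ is an interior point of $I$ that has valence two in $T$, does not lie in $Fp$, and has $n_t([gp,g'p])<\infty$ for all $g,g'$. For such a $t$, the orbit $Ft$ meets every segment in a finite set. It therefore defines a simplicial tree $T_t$. The edges of $T_t$ are the points of $Ft$, and its vertices are the maximal subtrees of $T$ that miss $Ft$.

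If $g$ fixes $t$, then $g^2$ preserves both directions at $t$, so it fixes a nondegenerate subarc of $I$. Hence $g^2$ commutes with $z$, and $g\in Z$. Thus $T_t$ has cyclic edge stabilizers. It has unbounded orbits because, by minimality, $t$ lies on the axis of a hyperbolic element. Distance in $T_t$ between the vertices containing $p$ and $vp$ is at most $n_t([p,vp])$. So Lemma~\ref{l:simplicial} gives an integer $C$, depending on $t$, such that
\[
n_t([p,vp])\geq|v|/C-C\quad\text{for all words $v$ of $L_\xi$.}
\]
A single $C$ works for a set of $t$ of measure $\lambda>0$. Integrating over this set and using \eqref{e:average}, we get $e\cdot d(p,vp)\geq\lambda(|v|/C-C)$ for all words $v$ of $L_\xi$.
\end{proof}

\begin{prop}\label{p:dl}
Let $\xi\in\partial\FF$ be free, let $L'$ be a lamination disjoint from $L_\xi$, and let $K>0$. There are $M$ and $D$ such that, for every $X\in\cH_K$ with $R(X)>D$, one of the two laminations $N_M(L_\xi)$, $N_M(L')$ has both of the following properties:
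\begin{enumerate}
\item it is realized in $X$;
\item every $g\in F$ whose axis is one of its leaves satisfies $\ell_X(g)\geq R(X)\|g\|/D$.
\end{enumerate}
The statement remains true if $M$ and $D$ are increased.
\end{prop}

\begin{proof}
The last sentence is clear. Suppose the proposition fails. For each $n$, let $X_n$ be a counterexample for $M=D=n$, and put $R_n=R(X_n)>n$. Choose $x_n\in X_n$ moved at most $2R_n$ by each element of $S$. An ultralimit of the pointed spaces $(X_n,d/R_n,x_n)$ is an $\RR$-tree with an $F$-action and a basepoint $x$. Every point of it is moved at least $1$ by some element of $S$, so there is no global fixed point.

Suppose $u$ and $v$ fix a nondegenerate arc of this tree. Then, along the ultrafilter, they move two points of $X_n$ by $o(R_n)$, and the distance between these points is comparable to $R_n$. By Lemma~\ref{l:acyl}, $u$ and $v$ commute. So arc stabilizers are cyclic, and Lemma~\ref{l:bind} applies to the minimal subtree. We obtain $L\in\{L_\xi,L'\}$ and $C$ with $d(x,vx)\geq|v|/C-C$ for all words $v$ of $L$.

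Let $M_0,C'$ be given by (H5) for the constant $C+1$. There are finitely many words of length at most $M_0$. So, for a set of $n$ in the ultrafilter, all words $v$ of $L$ of length at most $M_0$ satisfy
\[
d(x_n,vx_n)/R_n\geq|v|/(C+1)-(C+1).
\]
The space $(X_n,d/R_n)$ is $1$-hyperbolic. By (H5), all words $v$ of $N_{M_0}(L)$ then satisfy $d(x_n,vx_n)/R_n\geq|v|/C'-C'$. Applying this to powers of a cyclically reduced word gives $\ell_{X_n}(g)\geq R_n\|g\|/C'$ whenever the axis of $g$ lies in $N_{M_0}(L)$. For $n\geq\max\{M_0,C'\}$, this contradicts the choice of $X_n$.
\end{proof}

To restate this in terms of $\FF$, we need dual laminations to vary upper semicontinuously. For trees this goes back to Coulbois, Hilion and Lustig; compare \cite{dkt16}. We prove the version that we need.

\begin{lem}\label{l:semi}
For each $\xi\in\partial\FF$ and each $M$, there is an open neighborhood $V$ of $\xi$ in $\overline\FF$ such that $L_z\subset N_M(L_\xi)$ for all $z\in V$.
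\end{lem}

\begin{proof}
Otherwise there are $z_n\to\xi$ and leaves $l_n$ of $L_{z_n}$, all containing a fixed word of length $M$ that is not a word of $L_\xi$. After translating and passing to a subsequence, the $l_n$ converge to a line $l\notin L_\xi$.

Choose very small trees $T_n$ with $L_{z_n}\subset L(T_n)$, as follows. If $z_n\in\partial\FF$, take any tree in the class $z_n$. If $z_n$ is a factor, take a rose in which that factor is a subrose, and shrink the petals of the subrose to a point. In the first case $T_n$ is a limit of points of $CV_r$ whose projections converge to $z_n$. In the second it is a limit of points whose projections are uniformly close to $z_n$. Fix a metric on $\overline{CV_r}$. We can then pick $Y_n\in CV_r$ within $1/n$ of $T_n$, with $\pi(Y_n)\to\xi$. By compactness and (F1), a subsequence of the $T_n$ converges to a tree $T$ in the class $\xi$. We rescale so that $\ell_{T_n}\to\ell_T$.

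Fix $p\in T$ and $\varepsilon>0$. By (F2) and (T2), there is a basis $S'$ with $\mathrm{vol}(S',p)<\varepsilon$. Let $p_n\in T_n$ be as in (T3). Any subword $v$ of $l$, written in $S'$, is a subword of $l_n$ for large $n$. Applying (T1) in $T_n$ and taking the limit gives $d(p,vp)\leq2\varepsilon$. Append at most one letter of $S'^{\pm1}$ to make $v$ cyclically reduced. The resulting element has translation length at most $3\varepsilon$ in $T$. As $v$ exhausts $l$, suitable conjugates of these elements have axes converging to $l$. Since $\varepsilon$ was arbitrary, $l\in L(T)=L_\xi$, a contradiction.
\end{proof}

\begin{thm}\label{t:dl}
Let $\xi\neq\eta$ be points of $\partial\FF$, with $\xi$ free, and let $X_n\in\cH_K$. Suppose there are primitive elements $g_n\to\xi$ and $g_n'\to\eta$ for which $\ell_{X_n}(g_n)/\|g_n\|$ and $\ell_{X_n}(g'_n)/\|g'_n\|$ are bounded. Then $R(X_n)$ is bounded.
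\end{thm}

\begin{proof}
Let $E\geq1$ bound both ratios. By (F1) and (F4), $L_\eta$ is disjoint from $L_\xi$. Let $M,D$ be given by Proposition~\ref{p:dl} with $L'=L_\eta$. By Lemma~\ref{l:semi}, for large $n$ the axis of $g_n$ lies in $N_M(L_\xi)$ and the axis of $g'_n$ lies in $N_M(L_\eta)$. For these $n$ we get $R(X_n)\leq DE$.
\end{proof}

\section{Long Transvections}\label{S:Transvections}

For $k,N\geq1$, consider the positive word
\[
w_{k,N}=(ab)^N(ab^2)^N\,(a^2b)^N(a^2b^2)^N\cdots(a^kb)^N(a^kb^2)^N.
\]
Let $\theta_{k,N}$ be the automorphism that sends $c$ to $c\,w_{k,N}$ and fixes the other elements of $S$. In this section we show that, for suitable $k$ and $N$, the bases $S$ and $\theta_{k,N}(S)$ cannot both have small displacement in a space of $\cH_K$. We then describe the effect of $\theta_{k,N}$ on laminations.

\begin{lem}\label{l:lox}
Given $K$ and $D$, there is a $k$ with the following property. If $X\in\cH_K$, and $a$ and $b$ move some $x\in X$ by at most $D$, then one of the elements $a^jb$, $a^jb^2$ with $1\leq j\leq k$ has $\ell_X\geq1$.
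\end{lem}

\begin{proof}
Put $\rho=C_K(3D+3+\Delta)$. We first claim that for every $y\in X$ there is an $s\in\{a,b\}$ with $(y|sy)_x\leq\rho$. Let $t$ be the smaller of the two Gromov products, and let $q\in[x,y]$ be at distance $t$ from $x$. Let $s\in\{a,b\}$. By (H1), $q$ is within $\Delta$ of the point $q'\in[x,sy]$ at distance $t$ from $x$. Since $d(x,sx)\leq D$, the point $q'$ is within $D+1$ of the geodesic $s[x,y]$. Comparing distances from $sx$ shows that it is within $3D+2$ of $sq$. So $a$ and $b$ move both $x$ and $q$ by at most $3D+2+\Delta$. Lemma~\ref{l:acyl} gives $t\leq\rho$, proving the claim.

Let $t_0=3D+2\rho+3\Delta+1$, and choose $k$ with $\log(k-1)>Kt_0$. The elements $a^jb$ with $1\leq j\leq k-1$ freely generate a free semigroup. By \eqref{e:count}, one of them, say $g=a^jb$, has $d(x,gx)>t_0$. If $(gx|g^{-1}x)_x\leq\rho+\Delta$, then $\ell_X(g)\geq1$ by (H4).

Otherwise, choose $s\in\{a,b\}$ with $(gx|sgx)_x\leq\rho$. By (H1), $(g^{-1}x|sgx)_x\leq\rho+\Delta$. The point $(sg)^{-1}x$ is within $D$ of $g^{-1}x$, so
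\[
(sgx\,|\,(sg)^{-1}x)_x\leq\rho+\Delta+D,\qquad d(x,sgx)\geq t_0-D.
\]
By (H4), $\ell_X(sg)\geq1$. Finally, $ag=a^{j+1}b$, and $bg$ is conjugate to $a^jb^2$.
\end{proof}

\begin{lem}\label{l:long}
Given $K$, $D$ and $E$, let $k$ be as in Lemma~\ref{l:lox}. Then the following holds for all sufficiently large $N$. If $X\in\cH_K$, and $a$ and $b$ move $x\in X$ by at most $D$, then $d(x,w_{k,N}x)>E$.
\end{lem}

\begin{proof}
Let $m=2k$, and write $w_{k,N}=u_1^N\cdots u_m^N$ as in its definition. No $u_i$ is a proper power, and for $i\neq j$ the element $u_i$ is not conjugate to $u_j^{\pm1}$. Hence no conjugate of $u_i$ commutes with a conjugate of $u_j$.

Suppose that $d(x,w_{k,N}x)\leq E$. Put $p_i=u_1^N\cdots u_i^N$ and $p_0=1$. Consider the geodesic polygon with sides $\sigma_i=[p_{i-1}x,p_ix]$ for $1\leq i\leq m$, together with a closing side $\sigma_0$ of length at most $E$. The element
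\[
v_i=p_{i-1}u_ip_{i-1}^{-1}=p_iu_ip_i^{-1}
\]
moves both ends of $\sigma_i$ by at most $(k+2)D$. By (H2), it moves every point of the $m$-neighborhood of $\sigma_i$ by at most $D'=3(k+2)D+4+2m$.

By Lemma~\ref{l:lox}, some $u_i$ has $\ell_X(u_i)\geq1$. Then $\sigma_i$ has length at least $N$. Choose $m+1$ points on $\sigma_i$ at pairwise distance at least $N/m$. Each of them is within $m$ of one of the other $m$ sides. So two of them are within $m$ of the same side $\sigma_j$, with $j\neq i$. If $j=0$, then $N/m\leq E+2m$. If $j\neq0$, then the noncommuting elements $v_i$ and $v_j$ move both points by at most $D'$, and Lemma~\ref{l:acyl} gives $N/m\leq C_K(D'+1)$. In both cases $N$ is bounded in terms of $K$, $D$ and $E$.
\end{proof}

\begin{prop}\label{p:slide}
Given $K$ and $D$, there is a $k$ such that the following holds for all sufficiently large $N$, with $\theta=\theta_{k,N}$. Every $X\in\cH_K$ satisfies $R(X)>D$ or $R(X^\theta)>D$.
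\end{prop}

\begin{proof}
Suppose $R(X)\leq D$ and $R(X^\theta)\leq D$. Choose a point $x$ moved at most $D+1$ by each element of $S$, and a point $x'$ moved at most $D+1$ by each element of $\theta(S)$. Both bases contain $a$ and $b$, so $d(x,x')\leq C_K(D+2)$ by Lemma~\ref{l:acyl}. Therefore $w_{k,N}=c^{-1}\theta(c)$ moves $x$ by at most
\[
E=2(D+1)+2C_K(D+2).
\]
If $k$ and $N$ are chosen as in Lemma~\ref{l:long} for the constants $K$, $D+1$ and $E$, this is impossible.
\end{proof}

Let $Y$ be the lamination consisting of all lines that contain at most two letters from $\{c,c^{-1}\}$. Say that a line has \emph{gaps at most $q$} if each of its subwords of length $q+1$ contains $c$ or $c^{-1}$. If $\xi\in\partial\FF$, then there is a $q$ such that all leaves of $L_\xi$ have gaps at most $q$. Otherwise a limit of leaves would be carried by the proper free factor $\langle S\setminus\{c\}\rangle$. In particular, $L_\xi$ is disjoint from $Y$.

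\begin{lem}\label{l:gaps}
Fix $k$, $q$ and $M$. For all sufficiently large $N$, both $\theta_{k,N}$ and $\theta_{k,N}^{-1}$ send every line with gaps at most $q$ into $N_M(Y)$.
\end{lem}

\begin{proof}
Write $w=w_{k,N}$, and fix $z\in F$. Clearly $|w^{\pm1}z|$ and $|zw^{\pm1}|$ tend to infinity with $N$. If $z\neq1$, so do $|wzw^{-1}|$ and $|w^{-1}zw|$. Indeed, otherwise infinitely many of the $w_{k,N}$ would lie in one left or right coset of the centralizer of $z$. Apart from a bounded prefix and suffix, the reduced words in such a coset are powers of one fixed word. So they cannot contain arbitrarily high powers of both $ab$ and $ab^2$. Take $N$ so large that all these lengths exceed $M$ whenever $|z|\leq q$.

A line with gaps at most $q$ has the form $\cdots c^{e_i}z_ic^{e_{i+1}}z_{i+1}\cdots$, where $e_i=\pm1$, the word $z_i$ does not involve $c$, and $|z_i|\leq q$. Also $z_i\neq1$ if $e_{i+1}=-e_i$. The automorphism $\theta_{k,N}$ replaces $z_i$ by
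\[
wz_i,\qquad z_iw^{-1},\qquad wz_iw^{-1},\qquad z_i
\]
according as $(e_i,e_{i+1})$ is $(1,1)$, $(-1,-1)$, $(1,-1)$ or $(-1,1)$. So no letter $c^{\pm1}$ cancels. In the image, each $c$ is followed by more than $M$ letters other than $c^{\pm1}$, and each $c^{-1}$ is preceded by more than $M$ such letters. Hence a subword of length $M$ contains at most two letters $c^{\pm1}$, and so is a word of $Y$. The argument for $\theta_{k,N}^{-1}$ is the same, with $w^{-1}$ in place of $w$.
\end{proof}

\section{The Proof}\label{S:Proofs}

\begin{df}[Long sets]
An open set $U\subset\overline\FF$ is \emph{$\varepsilon$-long} in $X$ if $L_z$ is realized in $X$ for every $z\in U$, and $\ell_X(g)\geq\varepsilon\|g\|$ for every primitive element $g$ that gives a vertex in $U$.
\end{df}

\begin{thm}\label{t:forbidden}
Let $\xi_-,\xi_+\in\partial\FF$ be free, not necessarily distinct, and let $K>0$. There are a transvection $\theta=\theta_{k,N}$ with $\theta\xi_+\neq\xi_-$, open neighborhoods $U_-$ of $\xi_-$ and $U_+$ of $\theta\xi_+$ in $\overline\FF$, and $\varepsilon>0$, such that in every $X\in\cH_K$ at least one of $U_-$, $U_+$ is $\varepsilon$-long.
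\end{thm}

\begin{proof}
Choose $q$ so that the leaves of $L_{\xi_-}$ and $L_{\xi_+}$ have gaps at most $q$. Choose $M\geq3q+3$ and $D$ so that Proposition~\ref{p:dl} holds for both pairs $(L_{\xi_-},Y)$ and $(L_{\xi_+},Y)$. Put $P_\pm=N_M(L_{\xi_\pm})$. The leaves of $P_\pm$ also have gaps at most $q$. Note that $M$ and $D$ have been chosen before the transvection.

Now choose $\theta=\theta_{k,N}$ so that Proposition~\ref{p:slide} holds for $K$ and $D$, and Lemma~\ref{l:gaps} holds for $q$ and $M$. Then
\[
\theta(P_+)\subset N_M(Y),\qquad\theta^{-1}(P_-)\subset N_M(Y).
\]
Every word of $L_{\xi_-}$ of length $M$ contains at least three letters $c^{\pm1}$, so $L_{\xi_-}$ is disjoint from $N_M(Y)$. Hence $\theta\xi_+\neq\xi_-$. By Lemma~\ref{l:semi}, there are open neighborhoods $V_\pm$ of $\xi_\pm$ with $L_z\subset P_\pm$ for all $z\in V_\pm$. Set
\[
U_-=V_-,\qquad U_+=\theta V_+,\qquad\varepsilon=1/(|w_{k,N}|+1).
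\]

Let $X\in\cH_K$. By Proposition~\ref{p:slide}, there are two cases.

Suppose $R(X)>D$. Apply Proposition~\ref{p:dl} to $X$ and the pair $(L_{\xi_-},Y)$. It shows that one of $P_-$, $\theta(P_+)$ is realized in $X$, and that elements with axes in that lamination satisfy $\ell_X(g)\geq\|g\|$. So $U_-$ or $U_+$ is $1$-long.

Suppose $R(X^\theta)>D$. Apply Proposition~\ref{p:dl} to $X^\theta$ and the pair $(L_{\xi_+},Y)$. It shows that one of $P_+$, $\theta^{-1}(P_-)$ is realized in $X^\theta$, with the corresponding bound on lengths. So one of $\theta(P_+)$, $P_-$ is realized in $X$, and elements with axes in that lamination satisfy
\[
\ell_X(g)=\ell_{X^\theta}(\theta^{-1}g)\geq\|\theta^{-1}g\|\geq\varepsilon\|g\|.
\]
Again $U_-$ or $U_+$ is $\varepsilon$-long.
\end{proof}

\begin{lem}\label{l:kappa}
Let $K$ and $U_\pm$ be as in Theorem~\ref{t:forbidden}. Let $\varphi$ be fully irreducible, and suppose its repelling and attracting points satisfy $\varphi^-\in\alpha U_-$ and $\varphi^+\in\alpha U_+$ for some $\alpha\in\Out(F)$. Then $\kappa(\varphi)\geq K$.
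\end{lem}

\begin{proof}
Since $\kappa$ is a conjugacy invariant, we may assume $\alpha=1$. Suppose $X\in\cH_K$ and $\ell_X\circ\varphi^j=\ell_X$ for some $j\geq1$. For large $n$, the primitive conjugacy classes $\varphi^{\pm jn}(a)$ give vertices in $U_\pm$. Their lengths in $X$ all equal $\ell_X(a)$, while $\|\varphi^{\pm jn}(a)\|\to\infty$. So neither $U_-$ nor $U_+$ is $\varepsilon$-long in $X$, contrary to Theorem~\ref{t:forbidden}.
\end{proof}

We turn to random walks. Let $\mu$ be full, and let $(\gamma_i)_{i\in\ZZ}$ be independent with law $\mu$. Put $\varphi_0=1$, and for $n\geq1$ put
\[
\varphi_n=\gamma_1\cdots\gamma_n,\qquad\varphi_{-n}=\gamma_0^{-1}\gamma_{-1}^{-1}\cdots\gamma_{1-n}^{-1}.
\]
Let $\Gamma$ be a normal subgroup as in the definition of a full measure. The fixed points of the loxodromic elements of $\Gamma$ form an $\Out(F)$-invariant set. Since $\Out(F)$ acts coboundedly on $\FF$, this set is dense in $\partial\FF$. The action of $\Gamma$ is nonelementary.

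By Maher and Tiozzo \cite[Theorem 1.1]{mt18}, the sequences $\varphi_{\pm n}o$ almost surely converge to points $\zeta_\pm\in\partial\FF$, whose laws $\nu_\pm$ are nonatomic and stationary. No moment condition is needed. The measure $\nu_+$ is the \emph{hitting measure}. The support of $\nu_\pm$ is closed, infinite and $\Gamma$-invariant, so it contains the fixed points of all loxodromics in $\Gamma$. Thus $\nu_+$ and $\nu_-$ have full support.

\begin{lem}\label{l:walk}
Let $U_\pm$ be open subsets of $\overline\FF$ that meet $\partial\FF$, and let $\Omega=\bigcup_{\alpha\in\Out(F)}\alpha U_-\times\alpha U_+$.
\begin{enumerate}
\item Almost surely, there are infinitely many $i>0$ with $\zeta_+\in\varphi_iU_+$ and $o\in\varphi_iU_-$.
\item With probability tending to $1$, the element $\varphi_n$ is fully irreducible and $(\varphi_n^-,\varphi_n^+)\in\Omega$.
\end{enumerate}
\end{lem}

\begin{proof}
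The points $\zeta_-$ and $\zeta_+$ are independent and their laws have full support. So for some $n_0$, the event
\[
\zeta_+\in U_+,\qquad\zeta_-\in U_-,\qquad\varphi_{-n}o\in U_-\ \text{ for all }n\geq n_0
\]
has positive probability. Shifting the increments by $i$ replaces $\varphi_n$ by $\varphi_i^{-1}\varphi_{i+n}$, and $\zeta_\pm$ by $\varphi_i^{-1}\zeta_\pm$. The shift is ergodic, so almost surely the shifted event occurs for infinitely many $i\geq n_0$. Taking $n=i$ in the last condition gives (1). We also see that $(\zeta_-,\zeta_+)\in\Omega$ almost surely. That is, $(\nu_-\times\nu_+)(\Omega)=1$.

For (2), let $m=\lfloor n/2\rfloor$ and $\beta_n=\gamma_{m+1}\cdots\gamma_n$. Convergence to the boundary shows that $(\varphi_no|\varphi_mo)_o\to\infty$ in probability. The pair $(\varphi_n^{-1},\beta_n^{-1})$ has the same law as $(\varphi_{-n},\varphi_{-(n-m)})$, so $(\varphi_n^{-1}o|\beta_n^{-1}o)_o\to\infty$ in probability as well. The elements $\varphi_m$ and $\beta_n$ are independent. Hence $(\varphi_n^{-1}o,\varphi_no)$ converges in law to $\nu_-\times\nu_+$.

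This measure gives no mass to the diagonal, so $(\varphi_no|\varphi_n^{-1}o)_o$ is bounded in probability, while $d(o,\varphi_no)\to\infty$. By (H4), $\varphi_n$ is loxodromic with probability tending to $1$, and $(\varphi_n^-,\varphi_n^+)$ also converges in law to $\nu_-\times\nu_+$. Since $\Omega$ is open and has measure one, (2) follows.
\end{proof}

To produce lone axes we use the work of Kapovich and Pfaff \cite{kp15}, which relies on the criterion of \cite{mp16}. For $x,y\in S^{\pm1}$ with $y\neq x^{\pm1}$, write $[x\mapsto yx]$ for the corresponding elementary Nielsen automorphism. An ordered pair $([x\mapsto yx],[x'\mapsto y'x'])$ is \emph{admissible} if either $x'=x$ and $y'\neq y^{-1}$, or $y'=x$ and $x'\neq y^{-1}$. A sequence $\tau_1,\dots,\tau_n$ is \emph{admissible} if each consecutive pair is, and \emph{cyclically admissible} if in addition $(\tau_n,\tau_1)$ is admissible. The following two facts are established in the proof of \cite[Theorem A]{kp15}.
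\begin{enumerate}[label=(K\arabic*)]
\item Any elementary Nielsen automorphism can be joined to any other by an admissible sequence.
\item There is an admissible sequence $\mathfrak s$ such that, whenever $\tau_1,\dots,\tau_n$ is cyclically admissible and contains $\mathfrak s$ as a block, the composition $\tau_n\circ\cdots\circ\tau_1$ is ageometric and fully irreducible and has a lone axis.
\end{enumerate}

\begin{thm}\label{t:main}
Let $r\geq3$ and $K>0$.
\begin{enumerate}
\item If $\mu$ is full then, with probability tending to $1$, the element $\varphi_n$ is atoroidal and fully irreducible, and $\kappa(\varphi_n)\geq K$.
\item There is an ageometric fully irreducible $\varphi\in\Out(F_r)$ with a lone axis and $\kappa(\varphi)\geq K$.
\end{enumerate}
\end{thm}

\begin{proof}
We may assume $K>2$. Let
\[
\tau=[c^{-1}\mapsto a^{-1}c^{-1}],\qquad\tau'=[c^{-1}\mapsto b^{-1}c^{-1}].
\]
These send $c$ to $ca$ and to $cb$. By (K1), there is an admissible sequence $\mathfrak u$ that contains $\mathfrak s$ and begins and ends with $\tau$. It is cyclically admissible, so by (K2) its composition $\psi$ is ageometric and fully irreducible. In particular $\psi$ is atoroidal, and its fixed points $\xi_\pm=\psi^\pm$ are free. Let $\theta$ and $U_\pm$ be given by Theorem~\ref{t:forbidden}.

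By Lemmas~\ref{l:walk}(2) and~\ref{l:kappa}, with probability tending to $1$ the element $\varphi_n$ is fully irreducible and $\kappa(\varphi_n)\geq K$. Such an element is atoroidal, since otherwise it would be induced by a pseudo-Anosov and would have $\kappa\leq2$. This proves (1).

Since $w_{k,N}$ is a positive word, $\theta$ is the composition of a sequence of copies of $\tau$ and $\tau'$. All four ordered pairs formed from $\tau$ and $\tau'$ are admissible. Hence $j$ copies of $\mathfrak u$, followed by this sequence, form a cyclically admissible sequence. By (K2), $\theta\psi^j$ is ageometric and fully irreducible with a lone axis, for every $j\geq1$. As $j\to\infty$,
\[
\theta\psi^jo\to\theta\xi_+,\qquad(\theta\psi^j)^{-1}o=\psi^{-j}\theta^{-1}o\to\xi_-,
\]
and these two limits are distinct. By (H4), the attracting and repelling points of $\theta\psi^j$ converge to $\theta\xi_+$ and $\xi_-$. For large $j$ they lie in $U_+$ and $U_-$, and Lemma~\ref{l:kappa} gives (2).
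\end{proof}

\begin{thm}\label{t:ends}
There is a dense $G_\delta$ set $\mathcal R\subset\partial\FF$, of measure one for the hitting measure of every full $\mu$, with the following property. Let $\xi\in\mathcal R$, and let $F$ act with finite entropy on any geodesic hyperbolic space $X$. Then $L_\xi$ is realized in $X$, and no sequence of primitive elements $g_n\to\xi$ satisfies $\ell_X(g_n)/\|g_n\|\to0$.
\end{thm}

\begin{proof}
For each integer $K\geq1$, fix $U_\pm^K$ and $\varepsilon_K$ as in Theorem~\ref{t:forbidden}. For $n\geq1$, let $O_{K,n}$ be the union of the sets $\alpha U_+^K\cap\partial\FF$ over all $\alpha\in\Out(F)$ such that
\[
\alpha^{-1}o\in U_-^K\qquad\text{and}\qquad\|\alpha^{-1}(a)\|\geq n.
\]
Each $O_{K,n}$ is open. Put $\mathcal R=\bigcap_{K,n}O_{K,n}$.

Let $\mu$ be full. Almost surely $d(o,\varphi_i^{-1}o)=d(\varphi_io,o)\to\infty$. There are only finitely many conjugacy classes of each length, so $\|\varphi_i^{-1}(a)\|\to\infty$. By Lemma~\ref{l:walk}(1), almost surely $\zeta_+\in O_{K,n}$ for all $K$ and $n$. So $\nu_+(\mathcal R)=1$. Since $\nu_+$ has full support, $\mathcal R$ is dense.

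Now let $\xi\in\mathcal R$, and let $X$ have finite entropy. After rescaling, $X\in\cH_K$ for some integer $K$. Choose $n$ with $\varepsilon_Kn>\ell_X(a)$, and choose $\alpha$ as in the definition of $O_{K,n}$ with $\xi\in\alpha U_+^K$. The element $\alpha^{-1}(a)$ gives a vertex of $U_-^K$, and
\[
\ell_{X^\alpha}(\alpha^{-1}(a))=\ell_X(a)<\varepsilon_K\|\alpha^{-1}(a)\|.
\]
So $U_-^K$ is not $\varepsilon_K$-long in $X^\alpha$. By Theorem~\ref{t:forbidden}, $U_+^K$ is. Since $\alpha$ changes cyclic word length by a bounded factor, the neighborhood $\alpha U_+^K$ of $\xi$ is $\varepsilon$-long in $X$ for some $\varepsilon>0$. Both conclusions follow.
\end{proof}

\section{Final Remarks}\label{S:Applications}

\noindent\textbf{Geometric structures on the mapping torus}

\smallskip

Theorem~\ref{t:main} rules out each of the following forms of hyperbolization.

\begin{cor}\label{c:geom}
Fix $r\geq3$, a full measure $\mu$, and $N\geq4$. With probability tending to $1$, the group $G_{\varphi_n}$ is word hyperbolic and none of the following holds for any $k\geq1$.
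\begin{enumerate}
\item $G_{\varphi_n^k}$ is the fundamental group of a complete Riemannian manifold of dimension at most $N$ with sectional curvature in $[-N,-1]$.
\item $G_{\varphi_n^k}$ is isomorphic to a discrete group of isometries of a rank one symmetric space of noncompact type and dimension at most $N$.
\item $G_{\varphi_n^k}$ acts on a CAT$(-1)$ space with entropy at most $N$.
\item $G_{\varphi_n^k}$ acts freely on a connected $N$-hyperbolic graph of valence at most $N$.
\end{enumerate}
There is also a lone axis automorphism in $\Out(F_r)$ with the same properties.
\end{cor}

\begin{proof}
Atoroidal automorphisms have word hyperbolic mapping tori. The groups are torsion-free, so (2) implies (1). In case (1) the universal cover is CAT$(-1)$, and volume comparison bounds the entropy by $(N-1)\sqrt N$. In case (4), scaling the graph by $1/N$ gives a $1$-hyperbolic space with entropy at most $N\log N$. So in every case, restricting the action to $F$ gives $\kappa\leq N^2$. Apply Theorem~\ref{t:main} with $K=N^2+1$.
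\end{proof}

Part (4) says that the groups $G_\varphi$ have no family of model spaces that are uniformly hyperbolic and of uniformly bounded geometry.

\bigskip

\noindent\textbf{Cannon--Thurston laminations}

\smallskip

Let $F$ be a subgroup of any word hyperbolic group, or a discrete subgroup of $\Isom(\HH^N)$ for any $N$. The resulting action has finite entropy. So for every $\xi\in\mathcal R$, the leaves of $L_\xi$ are uniform quasigeodesics there, and no Cannon--Thurston map identifies the two ends of any of them. The set $\mathcal R$ is the same for all of these embeddings, and their Cannon--Thurston maps are not assumed to exist. The entropy hypothesis cannot be dropped: by (T1), the leaves of $L_\xi$ have bounded image in any tree representing $\xi$.

\bigskip

\noindent\textbf{Free Kleinian groups in every dimension}

\smallskip

Discrete faithful representations of $F$ into $\Isom(\HH^N)$ give spaces in $\cH_{N-1}$. If $R$ is bounded along a sequence of such representations, then a subsequence converges after conjugation. So Theorem~\ref{t:dl} is an algebraic convergence theorem for free Kleinian groups in every dimension, and the same argument applies to the other rank one Lie groups. In Thurston's proof, the double limit theorem is applied to quasi-Fuchsian groups whose two ends have been prescribed by simultaneous uniformization. For free groups the convergence theorem survives, and Theorem~\ref{t:forbidden} shows that it is the freedom to prescribe the two ends that is lost.

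\begin{thebibliography}{DFWZ}

\bibitem[BCGS]{bcgs} G. Besson, G. Courtois, S. Gallot and A. Sambusetti, \emph{Curvature-free Margulis lemma for Gromov-hyperbolic spaces}, arXiv:1712.08386.

\bibitem[Bes88]{b88} M. Bestvina, \emph{Degenerations of the hyperbolic space}, Duke Math. J. 56 (1988).

\bibitem[BF92]{bf92} M. Bestvina and M. Feighn, \emph{A combination theorem for negatively curved groups}, J. Differential Geom. 35 (1992).

\bibitem[BF94]{bf94} M. Bestvina and M. Feighn, \emph{Outer limits}, preprint, 1994.

\bibitem[BF14]{bf14} M. Bestvina and M. Feighn, \emph{Hyperbolicity of the complex of free factors}, Adv. Math. 256 (2014).

\bibitem[BH92]{bh92} M. Bestvina and M. Handel, \emph{Train tracks and automorphisms of free groups}, Ann. of Math. 135 (1992).

\bibitem[BR15]{br15} M. Bestvina and P. Reynolds, \emph{The boundary of the complex of free factors}, Duke Math. J. 164 (2015).

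\bibitem[Bri00]{b00} P. Brinkmann, \emph{Hyperbolic automorphisms of free groups}, Geom. Funct. Anal. 10 (2000).

\bibitem[But16]{bu16} J. O. Button, \emph{Minimal dimension faithful linear representations of common finitely presented groups}, arXiv:1610.03712.

\bibitem[CL95]{cl95} M. Cohen and M. Lustig, \emph{Very small group actions on $\RR$-trees and Dehn twist automorphisms}, Topology 34 (1995).

\bibitem[CDP90]{cdp} M. Coornaert, T. Delzant and A. Papadopoulos, \emph{G\'eom\'etrie et th\'eorie des groupes}, Lecture Notes in Math. 1441, Springer, 1990.

\bibitem[CHL08]{chl08} T. Coulbois, A. Hilion and M. Lustig, \emph{$\RR$-trees and laminations for free groups II: the dual lamination of an $\RR$-tree}, J. Lond. Math. Soc. 78 (2008).

\bibitem[CHR15]{chr15} T. Coulbois, A. Hilion and P. Reynolds, \emph{Indecomposable $F_N$-trees and minimal laminations}, Groups Geom. Dyn. 9 (2015).

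\bibitem[DFWZ]{dfwz} S. Douba, B. Fl\'echelles, T. Weisman and F. Zhu, \emph{Cubulated hyperbolic groups admit Anosov representations}, arXiv:2309.03695.

\bibitem[DKT16]{dkt16} S. Dowdall, I. Kapovich and S. Taylor, \emph{Cannon--Thurston maps for hyperbolic free group extensions}, Israel J. Math. 216 (2016).

\bibitem[HW15]{hw15} M. Hagen and D. Wise, \emph{Cubulating hyperbolic free-by-cyclic groups: the general case}, Geom. Funct. Anal. 25 (2015).

\bibitem[Ham12]{h12} U. Hamenst\"adt, \emph{The boundary of the free splitting graph and the free factor graph}, arXiv:1211.1630.

\bibitem[HM11]{hm11} M. Handel and L. Mosher, \emph{Axes in outer space}, Mem. Amer. Math. Soc. 213 (2011).

\bibitem[KL09]{kl09} I. Kapovich and M. Lustig, \emph{Geometric intersection number and analogues of the curve complex for free groups}, Geom. Topol. 13 (2009).

\bibitem[KL10]{kl10} I. Kapovich and M. Lustig, \emph{Intersection form, laminations and currents on free groups}, Geom. Funct. Anal. 19 (2010).

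\bibitem[KL15]{kl15} I. Kapovich and M. Lustig, \emph{Cannon--Thurston fibers for iwip automorphisms of $F_N$}, J. Lond. Math. Soc. 91 (2015).

\bibitem[KP15]{kp15} I. Kapovich and C. Pfaff, \emph{A train track directed random walk on $\Out(F_r)$}, Internat. J. Algebra Comput. 25 (2015).

\bibitem[KLO16]{klo16} I. Kim, C. Lecuire and K. Ohshika, \emph{Convergence of freely decomposable Kleinian groups}, Invent. Math. 204 (2016).

\bibitem[KS02]{ks02} G. Kleineidam and J. Souto, \emph{Algebraic convergence of function groups}, Comment. Math. Helv. 77 (2002).

\bibitem[KoL19]{kl19} G. Kozma and A. Lubotzky, \emph{Linear representations of random groups}, Bull. Math. Sci. 9 (2019).

\bibitem[LL03]{ll03} G. Levitt and M. Lustig, \emph{Irreducible automorphisms of $F_n$ have north-south dynamics on compactified outer space}, J. Inst. Math. Jussieu 2 (2003).

\bibitem[MT18]{mt18} J. Maher and G. Tiozzo, \emph{Random walks on weakly hyperbolic groups}, J. Reine Angew. Math. 742 (2018).

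\bibitem[Min10]{m10} Y. Minsky, \emph{The classification of Kleinian surface groups, I: models and bounds}, Ann. of Math. 171 (2010).

\bibitem[MW26]{mw26} Y. Minsky and T. Wang, \emph{Ending currents of hyperbolic group actions}, arXiv:2610.18887.

\bibitem[Mit97]{m97} M. Mitra, \emph{Ending laminations for hyperbolic group extensions}, Geom. Funct. Anal. 7 (1997).

\bibitem[MP16]{mp16} L. Mosher and C. Pfaff, \emph{Lone axes in outer space}, Algebr. Geom. Topol. 16 (2016).

\bibitem[Ota96]{o96} J.-P. Otal, \emph{Le th\'eor\`eme d'hyperbolisation pour les vari\'et\'es fibr\'ees de dimension 3}, Ast\'erisque 235 (1996).

\bibitem[Pau88]{p88} F. Paulin, \emph{Topologie de Gromov \'equivariante, structures hyperboliques et arbres r\'eels}, Invent. Math. 94 (1988).

\bibitem[Pau89]{p89} F. Paulin, \emph{The Gromov topology on $\RR$-trees}, Topology Appl. 32 (1989).

\bibitem[Rey11]{r11} P. Reynolds, \emph{On indecomposable trees in the boundary of outer space}, Geom. Dedicata 153 (2011).

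\bibitem[Rey12]{r12} P. Reynolds, \emph{Reducing systems for very small trees}, arXiv:1211.3378.

\bibitem[Thu86]{t86} W. Thurston, \emph{Hyperbolic structures on 3-manifolds, II: surface groups and 3-manifolds which fiber over the circle}, arXiv:math/9801045.

\end{thebibliography}

\end{document}
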